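\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\A{{\mathbb A}}
\newcommand\C{{\mathbb C}}
\newcommand\D{{\mathbb D}}
\newcommand\F{{\mathbb F}}
\renewcommand\P{{\mathbb P}}
\newcommand\kk{{\mathbf k}}
\newcommand\pp{{\mathfrak p}}
\newcommand\cU{{\mathcal U}}
\newcommand\cY{{\mathcal Y}}
\newcommand\Kbar{\overline{K}}
\newcommand\Fbar{\overline{F}}
\newcommand\End{\operatorname{End}}
\newcommand\eps{\varepsilon}

\begin{document}

\title{Common torsion parameters for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi^1,\dots,\phi^g$ be Drinfeld modules of generic characteristic over an algebraic variety $X$, each with a marked point. We show that if $g>\dim X$ and the marked points are independent, then the parameters at which all of them are torsion, or merely have small canonical height, are not Zariski dense. This proves the analogues of the relative Manin--Mumford and relative Bogomolov conjectures for Drinfeld modules, in every rank and dimension. It also gives a uniform bound for the number of torsion points on a curve in a product of two Drinfeld modules. The proof combines global and local ingredients: an energy pairing turns small points into exact coincidences of torsion, and rigidity in Lubin--Tate groups turns these coincidences into a linear relation.
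\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$, and put $A=\F_p[T]$ and $F=\F_p(T)$. Consider a Drinfeld module $\phi$ of rank $r\ge1$ over a field containing $F$. It is given by an additive polynomial
$$\phi_T=T+g_1\tau+\cdots+g_r\tau^r,\qquad \tau(z)=z^p,\quad g_r\ne0,$$
which generates an action $n\mapsto\phi_n$ of $A$ on the affine line. A point is \emph{torsion} if it is killed by some nonzero $n\in A$, or equivalently if it is preperiodic for $\phi_T$. A Drinfeld module of generic characteristic for any other coefficient ring restricts to one for $A$, with the same torsion points and the same endomorphisms. We write $\End(\phi)$ for the endomorphism ring over an algebraic closure.

Let $K$ be a finitely generated extension of $F$ and $X$ an irreducible variety over $\Kbar$. A \emph{marked module} on $X$ is a pair $(\phi,a)$, where $a$ and the coefficients of $\phi_T$ are regular functions on $X$ and $g_r$ is invertible. For $a(x)$ to be torsion is one condition on $x\in X$. We study when more than $\dim X$ such conditions can hold at once on a Zariski dense set.

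The evident source of such coincidences is a linear relation. A \emph{twisted homomorphism} from $\phi$ to $\chi$ is an additive polynomial $f$ with $f\phi_T=\chi_{T^{p^j}}f$ for some $j\ge0$. It is a homomorphism if $j=0$. We call $(\phi^1,a_1),\dots,(\phi^g,a_g)$ \emph{dependent} if
$$f_1(a_1)+\cdots+f_g(a_g)=0$$
for twisted homomorphisms $f_i$ from $\phi^i$ to a common module $\chi$, not all zero. Here $\chi$ and the $f_i$ are taken over the algebraic closure of the field generated by the coefficients of the $\phi^i$. Let $\hat h_\phi$ be the canonical height on $\Kbar$ (see \S\ref{heights}), which vanishes exactly at the torsion points. We prove:

\begin{theorem}\label{main}
Let $(\phi^1,a_1),\dots,(\phi^g,a_g)$ be independent marked modules on $X$, with $g>\dim X$. Then there is an $\eps>0$ for which
$$\Big\{x\in X(\Kbar):\ \sum_{i=1}^g\hat h_{\phi^i_x}(a_i(x))\le\eps\Big\}$$
is not Zariski dense in $X$. In particular, the points at which all of the $a_i$ are torsion are not Zariski dense. If $\phi^1=\cdots=\phi^g=\phi$, it suffices to assume that the $a_i$ are linearly independent over $\End(\phi)$.
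\end{theorem}

\begin{cor}\label{curves}
Let $\phi$ be a Drinfeld module over a curve $X$, with marked points $a$ and $b$. If $a(x)$ and $b(x)$ are both torsion for infinitely many $x\in X(\Kbar)$, then $a$ and $b$ are linearly dependent over $\End(\phi)$.
\end{cor}

\begin{remark}
The statements about torsion hold over every algebraically closed field containing $F$. Indeed, the data are defined over some finitely generated $K$, and the torsion locus is a union of subvarieties defined over $\Kbar$.
\end{remark}

\subsection{Motivation and background}
Masser and Zannier proved the version of Corollary \ref{curves} for the Legendre family of elliptic curves \cite{MZ}. Their theorem is a case of the relative Manin--Mumford conjecture for abelian schemes, since proved by Gao and Habegger \cite{GaH}. The extension to points of small height is the relative Bogomolov conjecture \cite{Zh,DGH}. It was proved for fibered products of elliptic curves by DeMarco and Mavraki over a curve \cite{DM}, and by K\"uhne over any base \cite{Ku}. For the parallel theory of complex rational maps, see \cite{BD,JY}.

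For a power of one constant Drinfeld module, the Manin--Mumford statement was proposed by Denis \cite{De} and proved by Scanlon \cite{Sc}. Ghioca related its Bogomolov form to equidistribution \cite{Gh}. The problem in families was taken up by Ghioca and Hsia \cite{GhH}, whose work is the closest to ours. They treated certain polynomial families over the affine line. They showed that infinitely many common torsion parameters force $a$ and $b$ to have the same torsion parameters, and that constant points $a$ and $b$ must then be linearly dependent over $\overline\F_p$. More recently, Lee and Nam studied simultaneously preperiodic points for families of polynomials in characteristic $p$ \cite{LN}, and Binyamini, Novikov and Saettone developed the Pila--Zannier method for Drinfeld modules \cite{BNS}. To our knowledge, the general statement of Corollary \ref{curves} was open, as was Theorem \ref{main} for varying modules over a base of higher dimension.

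\subsection{Further results and proof strategy}
Theorem \ref{main} allows the modules to vary, so it has uniform consequences. Given modules $\phi$ and $\psi$, call an irreducible curve $C\subset\A^2$ a \emph{coset} if $f(x)+g(y)$ is constant on $C$ for some twisted homomorphisms $f$ and $g$, not both zero, from $\phi$ and $\psi$ to a common module. Call it a \emph{torsion coset} if the constant can be taken to be $0$.

\begin{theorem}\label{uniform}
For all $r,d\ge1$ there are constants $B$ and $\eps>0$, depending only on $p$, $r$ and $d$, with the following property. Let $\phi$ and $\psi$ have rank at most $r$ over an algebraically closed field $\Omega\supset F$, and let $C\subset\A^2$ be an irreducible curve of degree at most $d$.
\begin{enumerate}
\item If $C$ is not a torsion coset, it contains at most $B$ torsion points of $\phi\times\psi$.
\item If $\Omega=\Fbar$ and $C$ is not a coset, it contains at most $B$ points with $\hat h_\phi(x)+\hat h_\psi(y)\le\eps$.
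\end{enumerate}
\end{theorem}

The proof of Theorem \ref{main} has two halves. The first uses an energy pairing, which we now describe. Let $W$ be a projective variety of dimension $N$ over an algebraically closed field $\kk$. Suppose the marked modules are defined over $\kk(W)$, with $\phi^i_T$ monic of degree $q_i$. Write $P(u)$ for the polar divisor of a rational function $u$, taken on a blow-up where $u$ is a morphism to $\P^1$. We set
\begin{equation}\label{pairing}
D_{i,k}=q_i^{-k}P\big(\phi^i_{T^k}(a_i)\big),\qquad D_1\cdots D_N=\lim_{k\to\infty}D_{1,k}\cdots D_{N,k}.
\end{equation}
Small points force this pairing to vanish, and its vanishing has an exact consequence.

\begin{theorem}\label{implication}
Let $W$ have dimension $m+1$, with marked modules $(\phi^0,a_0),\dots,(\phi^m,a_m)$ as above. Let $t\in\kk(W)$ be nonconstant, and let $X$ be an irreducible component of the geometric generic fiber of $t$. Write $\hat h_t$ for canonical heights over $\kk(t)$.
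\begin{enumerate}
\item If the points of $X$ with $\sum_i\hat h_t(a_i(x))\le\eps$ are Zariski dense for every $\eps>0$, then $D_0\cdots D_m=0$.
\item Suppose $D_0\cdots D_m=0$ and $D_1\cdots D_m\cdot P(t)>0$. Then, for $x$ in a dense open subset of $X$, we have $\hat h_t(a_0(x))=0$ whenever $a_1(x),\dots,a_m(x)$ are torsion.
\end{enumerate}
\end{theorem}

The second half of the proof converts such a coincidence into a relation. We call $\phi$ \emph{reduced} if $\phi_T$ is monic and the field $\End(\phi)\otimes F$ is separable over $F$.

\begin{theorem}\label{rigidity}
Let $X$ have dimension $m$ over $\Kbar$, and let $(\phi^0,a_0),\dots,(\phi^m,a_m)$ be reduced marked modules on $X$. Suppose that $\prod_{i\ne j}D_i>0$ on a projective closure of $X$, for every $j$. Suppose also that $a_0(x)$ is torsion for each $x\in X(\Kbar)$ at which $a_1,\dots,a_m$ are torsion. Then $\sum_i e_i(a_i)=0$ for some homomorphisms $e_i:\phi^i\to\phi^0$ with $e_0\ne0$.
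\end{theorem}

To prove Theorem \ref{rigidity}, we first find a relation in the formal group at each ordinary closed point, by a Galois argument borrowed from Boxall \cite{Bo}. Related rigidity theorems for formal groups are due to Chai \cite{Ch} and Serban \cite{Se}. These formal relations force the Frobenius elements of the $\phi^i$ to agree, so the modules are isogenous. What remains is a linear relation among the logarithms of the $a_i$. We move it to the place at infinity and apply Yu's transcendence theorem \cite{Yu}.

\subsection{Comparison with \cite{DKY}}
The first half follows the strategy of DeMarco, Krieger and Ye \cite{DKY}. On a surface fibered over a curve, \eqref{pairing} is the function field form of their adelic energy pairing. To compare a measure with a set of preperiodic points, they replace each point by a circle of radius $\delta^{3\ell_v}$, where $\ell_v$ is a local height of the parameters, refining \cite{FRL}. The escape rate on such a circle is $O(\delta\ell_v)$, while the energy cost grows only like $\ell_v\log(1/\delta)$. Lemma \ref{regularize} applies the same balance to a torsion hypersurface in any dimension. The Hodge index theorem enters as in Yuan--Zhang \cite{YZ}, and the descent along torsion hypersurfaces is in the spirit of \cite{MSW}.

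The second half has no counterpart in \cite{DKY}. There, the Julia set at an archimedean place determines the map. Here all places are non-archimedean, and the rigidity comes from the torsion points themselves.

\subsection{Effectiveness}
Unlike \cite{DKY}, we give no explicit constants. We also make no claim about special characteristic, or about intersections with subgroups of positive dimension.

\subsection{Outline}
Section \ref{examples} contains examples and the results that we quote. Theorem \ref{implication} is proved in Section \ref{energy}. Sections \ref{formal}--\ref{infinity} prove Theorem \ref{rigidity}. We deduce Theorem \ref{main} in Section \ref{mainproof} and Theorem \ref{uniform} in Section \ref{uniformproof}.

\section{Basic examples and background}\label{examples}

\subsection{Two constant points}
Let $\phi_T=T+s\tau+\tau^2$ over the $s$-line, so that $\End(\phi)=A$. Take $a=1$ and $b=\zeta\in\F_{p^2}\setminus\F_p$. For $z\in\F_{p^2}^*$ and $k\ge1$, the leading term of $\phi_{T^k}(z)$ as a polynomial in $s$ is $z^ps^{p^{2k-2}}$. Hence $a$ and $b$ are independent over $A$, although they are dependent over $\overline\F_p$. By Corollary \ref{curves}, they have finitely many common torsion parameters.

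\subsection{Twists are necessary}\label{twists}
Let $\phi_T=T+\tau$ and $\psi_T=(T^{1/p}+\tau)^p$. Their ranks are $1$ and $p$, so there is no nonzero homomorphism between them. But $\tau\psi_T=\phi_{T^p}\tau$, and so the curve $x=y^p$ contains infinitely many torsion points of $\phi\times\psi$.

Twists let us assume that all modules are reduced. Let $\phi$ be defined over an algebraically closed field, and suppose $E=\End(\phi)\otimes F$ has inseparable degree $p^j$ over $F$. Then $E^{p^j}$ is the separable closure of $F$ in $E$, so $T'=T^{1/p^j}$ lies in $E$. There is an isogeny $u:\phi\to\tilde\phi$ with $\End(\tilde\phi)$ the maximal order of $E$ \cite[\S4.7]{Go}. After rescaling, the endomorphism $\tilde\phi_{T'}$ is monic. Put
\begin{equation}\label{natural}
\phi^\natural_T=\tau^j\,\tilde\phi_{T'}\,\tau^{-j},\qquad f=\tau^ju.
\end{equation}
Then $\End(\phi^\natural)\otimes F=E^{p^j}$, so $\phi^\natural$ is reduced, and $f$ is a twisted homomorphism from $\phi$ to $\phi^\natural$.

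\subsection{Heights}\label{heights}
Let $t$ be transcendental over an algebraically closed field $\kk$. For $z\in\overline{\kk(t)}$, put $h_t(z)=\deg z/\deg t$, with both degrees computed on a curve over $\kk$ on which $z$ and $t$ are functions. The canonical height of $z$ for a module $\phi$ of rank $r$ is $\hat h_t(z)=\lim_k p^{-rk}h_t(\phi_{T^k}(z))$.

For $K$ finitely generated, fix a transcendence basis $t_1=T,t_2,\dots,t_e$ of $K$ over $\F_p$. Define $\hat h_\phi=\sum_l\hat h_{t_l}$, where $\hat h_{t_l}$ is formed over the algebraic closure of $\F_p(t_i:i\ne l)$. When $K$ is finite over $F$, this is the usual canonical height. Only finitely many elements have bounded degree over $K$ and bounded $\sum_l h_{t_l}$, so $\hat h_\phi$ vanishes exactly at the torsion points. A nonzero twisted homomorphism multiplies canonical heights by its degree.

\subsection{Quoted results}
A Drinfeld module over a finite field $\kappa$ of characteristic $\pp\subset A$ is \emph{ordinary} if its formal $A_\pp$-module has height one. In (B) and (C), $L$ is a finitely generated extension of $F$, and densities are Dirichlet densities of closed points on a model of $L$ of finite type over $\F_p$.

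\begin{enumerate}
\item[(A)] If a polynomial of degree at least $2$ over $\overline{\kk(t)}$ is not conjugate to one over $\kk$, then its points of canonical height zero are preperiodic \cite{Be}. A monic additive polynomial is conjugate to one over $\kk$ only if its coefficients lie in $\kk$.

\item[(B)] If $\phi$ is reduced and its endomorphisms are defined over $L$, then it has ordinary reduction at a set of closed points of density one \cite[Theorem 0.3]{Pi}.

\item[(C)] Suppose that the Frobenius endomorphisms of the reductions of $\phi$ and $\psi$ have the same minimal polynomial over $F$ at a set of closed points of density one. Then $\phi$ and $\psi$ are isogenous over $L$. Indeed, the Frobenius of a module of rank $r$ over $\kappa$ has absolute value $|\kappa|^{1/r}$ at infinity, and its characteristic polynomial is a power of its minimal polynomial \cite[\S4.12]{Go}. So the ranks and the characteristic polynomials agree. By the Chebotarev theorem \cite[Appendix B]{Pi}, the Brauer--Nesbitt theorem and semisimplicity \cite{Ta1}, the rational Tate modules are isomorphic. The Tate conjecture \cite{Ta2,Tm} then gives an isogeny.

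\item[(D)] Let $A_\pp^{\rm nr}$ be the completed maximal unramified extension of $A_\pp$, and let $G$ be a Lubin--Tate formal $A_\pp$-module. Over a complete Noetherian local $A_\pp^{\rm nr}$-algebra with residue field $\overline\F_p$, every formal $A_\pp$-module of height one is isomorphic to $G$, and $\End(G)=A_\pp$ \cite[\S\S1,4]{Dr}. The torsion of $G$ is isomorphic to $F_\pp/A_\pp$. Inertia acts on it through scalars, and every element of $A_\pp^*$ occurs \cite{LT}.

\item[(E)] Let $\phi$ be defined over $\Fbar\subset\C_\infty$, and let $u_1,\dots,u_n\in\C_\infty$ satisfy $\exp_\phi(u_i)\in\Fbar$. If the $u_i$ are linearly independent over $\End(\phi)\otimes F$, then they are linearly independent over $\Fbar$ \cite{Yu}.
\end{enumerate}

\section{The energy pairing}\label{energy}

In this section we prove Theorem \ref{implication}. We use only that each $\phi^i_T$ is a monic additive polynomial of degree $q_i\ge2$ over $\kk(W)$. The results therefore also apply to reductions modulo a prime of $A$.

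\subsection{Uniform approximation}
Choose a very ample class $H$ on $W$ and a divisor $Z\in|H|$, with equation $s_Z$, such that $t$, the $a_i$ and the coefficients of the $\phi^i_T$ all have the form $s/s_Z$ with $s\in H^0(W,H)$. A \emph{model} is a projective variety with a birational morphism to $W$. We compare divisors after pulling them back to a common normal model. Each $P(u)$ is pulled back from $\P^1$, so it is nef and $P(u)^2=0$.

Consider a prime divisor with multiplicity $b$ in $Z$, along which $u$ has a pole of order $\nu\ge0$. If $\nu>b$, then $\phi^i_T(u)$ has a pole of order exactly $q_i\nu$. Otherwise its pole has order at most $q_ib$. It follows that
\begin{equation}\label{approx}
0\le D_{i,k}\le Z,\qquad -2^{1-k}Z\le D_{i,l}-D_{i,k}\le2^{1-k}Z\quad(l\ge k).
\end{equation}
An effective divisor has non-negative intersection with nef classes. So \eqref{approx} shows that every intersection number of the $D_{i,k}$ with fixed Cartier divisors on a model converges as $k\to\infty$. We denote the limit by omitting $k$.

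The data restrict to any subvariety $Y\not\subset Z$, and \eqref{approx} holds there. We write $\cdot\,Y$ for intersection numbers formed on $Y$. The following properties are immediate.
\begin{itemize}
\item A product containing $D_i$ twice is zero. So is a product on $Y$ containing $D_i$, if $a_i$ is torsion on $Y$.
\item Replacing $a_i$ by $\phi^i_n(a_i)$, and $Z$ by a multiple, multiplies $D_i$ by $\deg\phi^i_n$.
\item Passing to a generically finite cover multiplies all products by its degree.
\item If $Y$ is the curve in $W$ given by a point $x$ of the generic fiber of $t$, then $D_i\cdot Y=\deg(t|_Y)\,\hat h_t(a_i(x))$.
\end{itemize}

\begin{lemma}\label{big}
Let $D$ be a sum of some of the $D_i$, and possibly $P(t)$. If $D^N>0$, then there are $\delta>0$ and a proper closed subset $E\supset Z$ of $W$ such that
$$D^{\dim Y}\cdot Y\ \ge\ \delta^{\dim Y}\,H^{\dim Y}\cdot Y$$
for all subvarieties $Y\not\subset E$. If the data are spread out over an integral base, then so is $E$, and the inequality holds in all fibers over a dense open subset of the base.
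\end{lemma}

\begin{proof}
Let $D^{(k)}$ be the corresponding sum at level $k$, with $g$ terms. It is a nef divisor on the closure of the graph of the functions involved, and this model is isomorphic to $W$ outside $Z$. For large $k$, the number $(D^{(k)})^N$ is bounded below, and $(D^{(k)})^{N-1}\cdot H$ is bounded above. By Siu's inequality \cite[Theorem 2.2.15]{La}, there is a rational $\delta>0$ such that $D^{(k)}-2\delta H$ is big for all large $k$.

Fix such a $k$ with $2^{1-k}g\le\delta$, and choose an effective $\Delta\sim_{\mathbb Q}D^{(k)}-2\delta H$. Let $E$ be the union of $Z$ and the image of $\Delta$. For $Y\not\subset E$ and $l\ge k$, the class $D^{(l)}-\delta H$ is effective on a model of $Y$, by \eqref{approx}. Both $D^{(l)}$ and $H$ are nef, so the inequality follows. The argument uses only \eqref{approx} and the single linear equivalence defining $\Delta$, and these persist in the fibers over a dense open set.
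\end{proof}

\subsection{When the pairing vanishes}
In the next two lemmas we assume that $N\ge2$ and
\begin{equation}\label{vanish}
D_1\cdots D_N=0,\qquad D_1\cdots D_{N-1}\cdot H>0.
\end{equation}

\begin{lemma}\label{hodge}
There is a constant $c\ge0$ such that
$$D_2\cdots D_N\cdot\alpha=c\,D_1\cdots D_{N-1}\cdot\alpha$$
for every Cartier divisor $\alpha$ on a model of $W$.
\end{lemma}

\begin{proof}
By the Hodge index theorem, the form $(\alpha,\beta)_l=\alpha\cdot\beta\cdot D_{2,l}\cdots D_{N-1,l}$ has at most one positive eigenvalue. For large $l$, the numbers $(H,H)_l\ge(D_{1,l},H)_l$ are bounded below by a positive constant. Put
$$c_l=\frac{(D_{N,l},H)_l}{(D_{1,l},H)_l},\qquad z_l=D_{N,l}-c_lD_{1,l}.$$
Then $c_l$ converges to some $c\ge0$, we have $(z_l,H)_l=0$, and
$$(z_l,z_l)_l=-2c_l\,D_{1,l}\cdots D_{N,l}\longrightarrow0.$$
The form is negative semidefinite on the orthogonal complement of $H$. The projection of a fixed $\alpha$ to that complement has bounded square as $l$ varies. By the Cauchy--Schwarz inequality, $(z_l,\alpha)_l\to0$.
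\end{proof}

We now apply Lemma \ref{hodge} to a regularization of the zero divisor of $a_1$.

\begin{lemma}\label{regularize}
If $Y\not\subset Z$ is a hypersurface on which $a_1$ vanishes, then $D_2\cdots D_N\cdot Y=0$.
\end{lemma}

\begin{proof}
By \eqref{vanish}, $a_1$ is not identically zero. Fix $k\ge1$. Pass to a normal model on which $D_{1,k}$ is defined and the ideal generated by $a_1s_Z$ and $s_Z^{k+1}$ is invertible, with divisor $\Gamma$. We may take this model to be finite over $W\setminus Z$. The class $M=(k+1)H-\Gamma$ is nef, and
$$\alpha=\operatorname{div}(a_1s_Z)-\Gamma\ \sim\ M-kH$$
is an effective Cartier divisor with a component mapping onto $Y$. Hence
\begin{equation}\label{Ybound}
0\le D_2\cdots D_N\cdot Y\le D_2\cdots D_N\cdot\alpha=c\,D_1\cdots D_{N-1}\cdot\alpha.
\end{equation}

At a point in the support of $\alpha$, the ideal is generated by $s_Z^{k+1}$. So $a_1/s^k$ is regular there, where $s$ is a local equation for $Z$. If $u/s^j$ is regular and $j\ge1$, then $\phi^1_T(u)/s^{j-1}$ is regular. Thus $\phi^1_{T^k}(a_1)$ is regular along $\alpha$, which means that $D_{1,k}$ and $\alpha$ are disjoint. We may therefore replace $D_1$ by $D_1-D_{1,k}$ on the right side of \eqref{Ybound}. Applying \eqref{approx} separately to $M$ and to $kH$ gives
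$$D_1\cdots D_{N-1}\cdot\alpha\ \le\ 2^{1-k}(2k+1)\,H^N.$$
The constant $c$ does not depend on $k$, and we let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{implication}}
For (1), suppose that $D_0\cdots D_m>0$, and apply Lemma \ref{big} to $D=\sum_iD_i$. If a point $x\in X$ gives a curve $Y\not\subset E$, then
$$\deg(t|_Y)\sum_i\hat h_t(a_i(x))=D\cdot Y\ge\delta\,H\cdot Y\ge\delta\deg(t|_Y).$$
This contradicts the density of small points.

For (2), apply Lemma \ref{big} to $D=D_1+\cdots+D_m+P(t)$. Let $x\in X$ give a curve $Y\not\subset E$ on which $a_1,\dots,a_m$ are torsion. We construct subvarieties $W=Y_0\supset Y_1\supset\cdots\supset Y_m\supset Y$, with $\dim Y_i=m+1-i$, such that $a_1,\dots,a_i$ are torsion on $Y_i$ and
$$D_{i+1}\cdots D_m\cdot D_0\cdot Y_i=0.$$
Suppose $Y_i$ is given and $i<m$. Lemma \ref{big} shows that $D^{m+1-i}\cdot Y_i>0$. On expanding, the only product that can be nonzero is $D_{i+1}\cdots D_m\cdot P(t)\cdot Y_i$. This product is therefore positive, and it stays positive when $P(t)$ is replaced by $H$. So \eqref{vanish} holds on $Y_i$ for the list $D_{i+1},\dots,D_m,D_0$.

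Choose $n\ne0$ such that $\phi^{i+1}_n(a_{i+1})$ vanishes on $Y$. This function is not identically zero on $Y_i$, by the positivity just shown. Let $Y_{i+1}\supset Y$ be a component of its zero set in $Y_i$. Lemma \ref{regularize} gives the required vanishing on $Y_{i+1}$. In the end $Y_m=Y$ and $D_0\cdot Y=0$, so $\hat h_t(a_0(x))=0$. \qed

\section{Torsion points in a formal group}\label{formal}

Fix a prime $\pp$ of $A$, identified with its monic generator, and let $G$ be as in (D). We write $+$ for its group law and $[c]$ for the action of $c\in A_\pp$. Let $O'=\overline\F_p[[\varpi]]$ be a finite purely inseparable extension of $A^{\rm nr}_\pp$. Put $R'=O'[[x_1,\dots,x_m]]$. Let $\D$ be the set of $m$-tuples of elements of positive valuation in an algebraic closure of the fraction field of $O'$.

\begin{prop}\label{localMM}
Let $\alpha_0,\dots,\alpha_m$ lie in the maximal ideal of $R'$, and suppose that $\varpi,\alpha_1,\dots,\alpha_m$ is a system of parameters. Suppose that $\alpha_0(x)$ is torsion in $G$ for each $x\in\D$ at which $\alpha_1,\dots,\alpha_m$ are torsion. Then $\sum_i[c_i]\alpha_i=0$ for some $c_i\in A_\pp$, not all zero.
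\end{prop}

\begin{proof}
The ring $R'$ is finite over the power series ring $O'[[\alpha_1,\dots,\alpha_m]]$. Let $\alpha=(\alpha_0,\dots,\alpha_m)$ and $V=\alpha(\D)\subset G^{m+1}$. By lying-over, $V$ projects onto $G^m$, and $V$ is the zero set of the kernel $I\ne0$ of the map $O'[[y_0,\dots,y_m]]\to R'$ given by $\alpha$.

Let $\mathcal T\subset\D$ be the set where $\alpha$ is torsion. No nonzero $g\in O''[[x_1,\dots,x_m]]$, with $O''$ finite over $O'$, vanishes on $\mathcal T$. Indeed, $g$ divides a nonzero power series in $\alpha_1,\dots,\alpha_m$. That series would vanish at all torsion points of $G^m$, contrary to Weierstrass preparation applied one variable at a time.

Let $\Sigma$ be the group of torsion points $s\in G^{m+1}$ with $V+s\subset V$, and let $\Sigma_0$ be the largest $A_\pp$-submodule of $\Sigma$. Since $I\neq0$, the module $\Sigma_0$ is a proper submodule of $(F_\pp/A_\pp)^{m+1}$. By duality, it is killed by a nonzero linear form $\lambda(y)=\sum[c_i]y_i$. The module $\Sigma_1=\{s:[\pp]s\in\Sigma_0\}$ contains $\Sigma_0$ with finite index. Choose finitely many representatives $s'$ for $\Sigma_1\setminus\Sigma$ modulo $\Sigma_0$. For each, choose $Q_{s'}\in I$ with $Q_{s'}(\alpha+s')\ne0$, and let $g$ be the product of these series.

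Take $x\in\mathcal T$ and put $y=\alpha(x)$. Suppose that $[\pp]y\notin\Sigma_0$, and let $k\ge1$ be maximal with $[\pp^k]y\notin\Sigma_0$. There is then a $u\in A_\pp$ such that $s=[u\pp^k]y$ lies in $\Sigma_1\setminus\Sigma$. By (D), the point $y+s=[1+u\pp^k]y$ is conjugate to $y$ over $O'$, so it lies in $V$. Hence $y+s'\in V$ for one of our representatives, and $g(x)=0$.

We conclude that $g\cdot\lambda([\pp]\alpha)$ vanishes on $\mathcal T$. Therefore $\lambda([\pp]\alpha)=0$.
\end{proof}

\section{Relations at the finite places}\label{finite}

Assume the hypotheses of Theorem \ref{rigidity}. The case $m=0$ is trivial, so let $m\ge1$. We may extend $K$ and replace $X$ by an open subset of a finite cover. So we assume that $X$ is smooth, affine and geometrically irreducible over $K$, and that all endomorphisms of the $\phi^i$ are defined over $K(X)$.

Spread $X$ out to a smooth morphism $\cU\to\cY$ of integral schemes of finite type over $\F_p$, where $\cY$ has function field $K$ and the marked modules extend to $\cU$. Let $T'=T^{1/p^\nu}\in K$ with $\nu$ maximal. Then $dT'\ne0$, and we may assume that $\cY$ is smooth over $\F_p[T']$. Apply Lemma \ref{big} to each sum $\sum_{i\ne j}D_i$. After shrinking $\cU$, we have:
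\begin{equation}\label{isolated}
\parbox{0.82\textwidth}{for each $j$, no fiber of $\cU\to\cY$ contains a subvariety of positive dimension on which the $a_i$ with $i\ne j$ are all torsion.}
\end{equation}
From now on we use only \eqref{isolated} and the hypothesis on torsion points. Both are preserved, after shrinking $\cU$, when the $a_i$ are replaced by their images under isogenies.

\subsection{The formal relation}\label{relation}
Let $\bar x\in\cU$ be a closed point at which all the $\phi^i$ are ordinary. Let $\kappa$ be its residue field and $\pp$ its image in $\operatorname{Spec}A$. Let $O=\kappa[[\varpi]]$ be the unramified extension, with residue field $\kappa$, of the completion of $\F_p[T']$ at the prime below $\bar x$.

By smoothness, the image of $\bar x$ in $\cY$ lifts to a ball of $O$-points. Since $O$ has infinite transcendence degree, one of these is a generic point of $\cY$. It gives an embedding of $K$ in the fraction field of $O$. The completed local ring of $\cU\times_\cY O$ at $\bar x$ is $R=O[[x_1,\dots,x_m]]$. Put $O'=\overline\F_p[[\varpi]]$, and define $R'$ and $\D$ as in Section \ref{formal}.

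Each $a_i(\bar x)$ is torsion, because $\kappa$ is finite. Replacing $a_i$ by $\phi^i_n(a_i)$ for a suitable $n\ne0$, we may assume that every $a_i$ lies in the maximal ideal of $R$. By \eqref{isolated}, $\varpi$ and any $m$ of the $a_i$ form a system of parameters. Let $\hat\phi^i$ be the formal $A_\pp$-module of $\phi^i$ over $R$. By (D), there are isomorphisms $\iota_i:\hat\phi^i\to G$ over $R'$. Put $\alpha_i=\iota_i(a_i)$.

Suppose that $\alpha_1,\dots,\alpha_m$ are torsion at $x\in\D$. Then $a_1,\dots,a_m$ are torsion at $x$, so $x$ is algebraic over $K$ by \eqref{isolated}. Hence $a_0(x)$ is torsion, and so is $\alpha_0(x)$. Proposition \ref{localMM} gives a nontrivial relation
\begin{equation}\label{formalrelation}
\sum_{i=0}^m[c_i]\,\iota_i(a_i)=0,\qquad c_i\in A_\pp.
\end{equation}
Any $m$ of the $\alpha_i$ are analytically independent over $O'$. So every nontrivial relation of this form has all of its coefficients nonzero.

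\subsection{The modules are isogenous}

\begin{prop}\label{isogenous}
Each $\phi^i$ is isogenous to $\phi^0$ over $K(X)$.
\end{prop}

\begin{proof}
Put $f_i=\iota_0^{-1}[c_i]\iota_i$. This is a homomorphism $\hat\phi^i\to\hat\phi^0$ over $R'$, and $\sum_if_i(a_i)=0$. The series $f_0$ is the action of $c_0$ on $\hat\phi^0$, so it is defined over $R$.

Let $\sigma$ be the automorphism of $R'$ over $R$ induced by the Frobenius of $\overline\F_p/\kappa$. By (D), $\sigma(f_i)=\iota_0^{-1}[c_i']\iota_i$ for some $c'_i\in A_\pp$, and $c'_0=c_0$. The $c_i'$ also satisfy \eqref{formalrelation}. The difference of the two relations omits the index $0$, so it is trivial. Thus every $f_i$ is defined over $R$.

The reduction of $f_i$ at $\bar x$ is therefore a nonzero homomorphism of formal modules over $\kappa$, and it commutes with $\tau^{[\kappa:\F_p]}$. Let $\pi_i$ be the Frobenius endomorphism of $\phi^i_{\bar x}$. The ring $A[\pi_i]$ acts faithfully on the formal module of $\phi^i_{\bar x}$, whose endomorphism ring is $A_\pp$. We have shown that $\pi_i$ and $\pi_0$ act by the same element of $A_\pp$. In particular they have the same minimal polynomial over $F$.

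By (B), the closed points $\bar x$ to which this argument applies have density one in $\cU$. The proposition follows from (C).
\end{proof}

\subsection{A relation among logarithms}
By Proposition \ref{isogenous}, we may assume that every $\phi^i$ is the same module $\phi=\phi^0$, of rank $r$. Let $\log_\phi=1+l_1\tau+l_2\tau^2+\cdots$ be its logarithm. It is characterized by $\log_\phi\phi_T=T\log_\phi$, and its coefficients are regular on $X$.

\begin{prop}\label{logs}
After a finite extension of $K$, and after replacing the $a_i$ by $\phi_n(a_i)$ for some $n\ne0$, there is a point $x_0\in X(K)$ at which all the $a_i$ vanish, with the following property. The series $u_i=\log_\phi(a_i)$ in the completed local ring $K[[z_1,\dots,z_m]]$ of $X$ at $x_0$ satisfy
\begin{equation}\label{logrelation}
u_0=\theta_1u_1+\cdots+\theta_mu_m,\qquad\theta_i\in K.
\end{equation}
\end{prop}

\begin{proof}
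Apply \S\ref{relation} at one ordinary closed point, with all the $\iota_i$ equal. We obtain $\sum_i\hat\phi_{c_i}(a_i)=0$ in $R'$, where $\hat\phi_c$ denotes the action of $c\in A_\pp$. Choose $x_0\in\D$ at which $a_1,\dots,a_m$ vanish. It is algebraic over $K$, and $a_0(x_0)$ is killed by a power of $\pp$. Multiply all of the $a_i$ by that power, and adjoin the coordinates of $x_0$ to $K$.

We have $\log_\phi\hat\phi_c=c\log_\phi$, because both sides have linear coefficient $c$ and intertwine $\phi_T$ with $T$. Expanding our relation at $x_0$ gives $\sum_ic_iu_i=0$, with coefficients in an extension of $K$. The $u_i$ are therefore linearly dependent over $K$. Finally, $u_i$ is a unit multiple of $a_i$, so $u_1,\dots,u_m$ form a system of parameters at $x_0$, by \eqref{isolated}. They are thus linearly independent, and we can solve for $u_0$.
\end{proof}

\section{The place at infinity}\label{infinity}

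In this section we show that the $\theta_i$ in \eqref{logrelation} lie in $\End(\phi)\otimes F$, where an endomorphism is identified with its linear coefficient. This will complete the proof of Theorem \ref{rigidity}. We normalize the absolute value of $\C_\infty$ by $|T|=p$.

\subsection{Choice of a polydisk}
Spread out $X$, $x_0$ and the $\theta_i$ over a variety with function field $K$, and pass to a reduced irreducible component over $\Fbar$. After shrinking, we obtain a smooth morphism of smooth $\Fbar$-varieties with a section $x_0$. We may assume that the $\theta_i$ are regular, that the $z_i$ are relative coordinates along the section, and that $x_0$ is an isolated common zero of $a_1,\dots,a_m$ in each fiber.

The series $u_i=\log_\phi(a_i)$ converge on a small $\C_\infty$-polydisk around an $\Fbar$-point of the section. There they satisfy $\exp_\phi(u_i)=a_i$. They also satisfy \eqref{logrelation}, since that identity holds for their Taylor expansions in $z$.

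On the central fiber, the map $(u_1,\dots,u_m)$ is finite at the origin, so its image contains a neighborhood of $0$. We can thus find a point at which the numbers $\log_p|u_i|$, for $1\le i\le m$, are finite and distinct modulo $\frac1{r!}\mathbb Z$. Take a smaller closed polydisk $\Delta$ around this point on which these $|u_i|$ are constant. We may assume that its center is algebraic and its radii lie in $|\Fbar^*|$.

Let $\Lambda_y=\ker\exp_{\phi_y}$ be the period lattice at $y$. The function $\exp_{\phi_y}(z)$ is analytic in $(y,z)$, and its derivative in $z$ is $1$. By the implicit function theorem, we may shrink $\Delta$ so that there is a column vector $\omega=(\omega_1,\dots,\omega_r)$ of analytic functions on $\Delta$ with entries in $\Lambda_y$ at each $y$, forming a basis at the center. After shrinking again, the norm
\begin{equation}\label{norm}
\beta\longmapsto|\beta_1\omega_1(y)+\cdots+\beta_r\omega_r(y)|\qquad\text{on }F_\infty^r
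\end{equation}
is independent of $y\in\Delta$. In particular $\omega(y)$ is a basis of $\Lambda_y\otimes F$ for every $y\in\Delta$.

\subsection{Proof of Theorem \ref{rigidity}}
Let $y\in\Delta$ be an $\Fbar$-point, and put $E_y=\End(\phi_y)\otimes F$. This field has degree at most $r$ over $F$, so $\log_p|E_y^*|\subset\frac1{r!}\mathbb Z$. By our choice of $\Delta$, the numbers $u_1(y),\dots,u_m(y)$ are linearly independent over $E_y$. By (E), they are independent over $\Fbar$. On the other hand, \eqref{logrelation} and (E) show that $u_0(y)$ lies in their span over $E_y$. Comparing coefficients gives $\theta_i(y)\in E_y$ for all $i$.

Fix $i$ and write $\theta=\theta_i$. For each algebraic $y\in\Delta$ we now have
$$\theta(y)\,\omega(y)=M_y\,\omega(y),\qquad M_y\in\operatorname{Mat}_r(F).$$
Since $\theta$ is bounded on $\Delta$ and \eqref{norm} is a fixed norm, the $M_y$ lie in a compact subset of $\operatorname{Mat}_r(F_\infty)$.

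Identify $\Delta$ with the unit polydisk. Choose algebraic points $y_1,y_2,\dots$ of $\Delta$ such that each nonzero polynomial over $\overline\F_p$ vanishes at the reductions of only finitely many of them. Every $g$ in the Tate algebra of $\Delta$ then satisfies $|g(y_k)|=\|g\|$ for large $k$. Pass to a subsequence along which $M_{y_k}$ converges, say to $M$. The entries of $\theta\omega-M\omega$ tend to $0$ along this subsequence, so they vanish identically. Evaluating at $y_1$ gives $M=M_{y_1}\in\operatorname{Mat}_r(F)$.

Now take $y\in\Delta(\C_\infty)$ generic over $\Fbar$, so that evaluation at $y$ embeds $K(X)$ in $\C_\infty$. We have $\theta_i(y)\Lambda_y\subset\Lambda_y\otimes F$ for every $i$. So there is an $n\ne0$ in $A$ for which each $n\theta_i(y)$ is the linear coefficient of an endomorphism $e_i$ of $\phi_y$. Multiplying \eqref{logrelation} by $n$ and applying the exponential gives
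$$\phi_n(a_0)=e_1(a_1)+\cdots+e_m(a_m)$$
at $y$. Since $y$ is generic, this is the required relation on $X$. \qed

\section{Proof of Theorem \ref{main}}\label{mainproof}

Suppose that $g>\dim X$ and that the set in Theorem \ref{main} is Zariski dense for every $\eps>0$. We must find a relation.

\subsection{Reduction to a minimal degenerate set}
Pass to an open subset of a finite cover of $X$, and replace each $(\phi^i,a_i)$ by $((\phi^i)^\natural,f_i(a_i))$ as in \eqref{natural}. Small points remain dense, and the modules are now reduced. It suffices to find a nontrivial relation $\sum e_i(f_i(a_i))=0$ in which the $e_i$ are homomorphisms to one of the $(\phi^j)^\natural$. Such homomorphisms are algebraic over the field of coefficients.

This also covers the last assertion of the theorem. Suppose that all the $\phi^i$ equal $\phi$, and write $f_i=\tau^ju$ as in \eqref{natural}. Then $e_i'=\tau^{-j}e_i\tau^j$ lies in $\End(\tilde\phi)$, and $\sum e_i'u(a_i)=0$. Composing with an isogeny $\tilde\phi\to\phi$ gives a nontrivial relation over $\End(\phi)$.

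We return to the notation $(\phi^i,a_i)$ for the reduced modules. For $J\subset\{1,\dots,g\}$, let $X_J$ be a projective variety whose function field is generated over $\Kbar$ by the $a_i$ and the coefficients of the $\phi^i$, for $i\in J$. Put $n_J=\dim X_J$. Call $J$ \emph{degenerate} if $|J|>n_J$, or if
$$\prod_{i\in J}D_i\cdot H^{n_J-|J|}=0\quad\text{on }X_J.$$
This does not depend on the model or on $H$. The full set is degenerate and the empty set is not. Choose a minimal degenerate $J$, and relabel it as $\{0,\dots,m\}$.

Replace $X$ by $X_J$, in which small points are still dense, and put $n=n_J$. For each $j\in J$, the set $J\setminus\{j\}$ is not degenerate. Pulling back along $X_J\dashrightarrow X_{J\setminus\{j\}}$ and using the projection formula, we find that $n\ge m$ and
\begin{equation}\label{circuit}
\prod_{i\ne j}D_i\cdot H^{n-m}>0\qquad\text{for every }j\in J.
\end{equation}

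\subsection{The case $n=m$}
Fix one element $t=t_l$ of the transcendence basis in \S\ref{heights}, and let $\kk$ be the corresponding constant field. Then $X$ is a component of the geometric generic fiber of $t$ on a projective variety $W$ over $\kk$, of dimension $m+1$. By \eqref{circuit}, we have $D_1\cdots D_m\cdot P(t)>0$ on $W$. Theorem \ref{implication} shows that, on a dense open subset of $X$, $\hat h_t(a_0(x))=0$ whenever $a_1(x),\dots,a_m(x)$ are torsion.

This holds for every $l$. So on a dense open subset of $X$, the point $a_0(x)$ is torsion whenever the others are. Theorem \ref{rigidity} now provides the relation.

\subsection{The case $n>m$}
Here $D_0\cdots D_m\cdot H^{n-m-1}=0$. Cut $X$ by $n-m-1$ generic hyperplanes, adjoining their coefficients to $K$, and put $\kk=\Kbar$ for the enlarged field. We obtain a variety $W$ over $\kk$ of dimension $m+1$ on which
$$D_0\cdots D_m=0,\qquad\prod_{i\ne j}D_i\cdot H>0\quad\text{for every }j.$$
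The generic point of $W$ maps to the generic point of $X$, so it suffices to find a relation on $W$.

The marked points and the coefficients define a generically finite map on $W$, so the sum of their polar divisors is big. Hence one of these functions $t$ satisfies $D_1\cdots D_m\cdot P(t)>0$. By Lemma \ref{hodge}, the products $\prod_{i\ne j}D_i$ are positive multiples of one another when paired with Cartier divisors. Thus
\begin{equation}\label{withT}
\prod_{i\ne j}D_i\cdot P(t)>0\qquad\text{for every }j.
\end{equation}
After relabeling, we may assume that $t$ is either $a_0$ or a coefficient of $\phi^0$.

Let $X'$ be a component of the geometric generic fiber of $t$. It has dimension $m$ and is defined over a finitely generated field. By Theorem \ref{implication}(2), on a dense open subset of $X'$ we have $\hat h_t(a_0(x))=0$ whenever $a_1(x),\dots,a_m(x)$ are torsion. At such a point, the coefficients of $\phi^0_x$ cannot all lie in $\kk$. If they did, then $a_0(x)=t$ would have canonical height $1$. So $a_0(x)$ is torsion, by (A).

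Together with \eqref{withT}, this verifies the hypotheses of Theorem \ref{rigidity} on an open subset of $X'$. We obtain a relation at the generic point of $X'$, which maps to the generic point of $W$. This completes the proof of Theorem \ref{main}, and of its special case Corollary \ref{curves}. \qed

\section{Uniform bounds on curves}\label{uniformproof}

We deduce Theorem \ref{uniform} by passing to fibered powers, as in \cite{DGH}. The triples $(\phi,\psi,C)$ in its statement are parameterized by a finite union of varieties over $\Fbar$. Let $S$ be an irreducible locally closed subset of one of them. By Noetherian induction, it suffices to prove the theorem over a dense open subset of $S$. We may assume that $S$ is affine and that its generic curve $C_\eta$ is geometrically integral.

Fix $k>\dim S$, and let $X$ be the $k$-th fibered power of the family of curves over $S$. It has dimension $\dim S+k<2k$. Its coordinates $x_1,y_1,\dots,x_k,y_k$ give $2k$ marked modules.

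Suppose first that they are dependent. Then $\sum_j(f_j(x_j)+g_j(y_j))=0$ on $C_\eta^k$, with coefficients algebraic over $\Fbar(S)$. Each summand must be constant, and so $C_\eta$ is a coset. The same is then true of $C_s$ for all $s$ in a dense open subset of $S$. Twisted homomorphisms preserve torsion, so a coset containing a torsion point is a torsion coset. Both assertions therefore hold over this open set.

Suppose next that they are independent. By Theorem \ref{main}, there are an $\eps'>0$ and a nonzero regular function $Q$ on $X$ that vanishes at all $\Fbar$-points of total height at most $\eps'$. It then also vanishes at all torsion points over $\Omega$. Write $Q$ as a polynomial of degree $e$ in the coordinates, with coefficients regular on $S$. For $s$ in a dense open subset of $S$, it does not vanish identically on $C_s^k$.

Let $\Sigma\subset C_s$ be the set of torsion points or, when $\Omega=\Fbar$, the set of points of height at most $\eps'/k$. Then $Q$ vanishes on $\Sigma^k$. If $|\Sigma|>de$, B\'ezout's theorem, applied to one factor at a time, would show that $Q$ vanishes on $C_s^k$. Hence $|\Sigma|\le de$. \qed

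\end{document}
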